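\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{setting}[lemma]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\grid}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{Multilevel Picard approximations compute\\
high-dimensional optimal transport maps in polynomial time}
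\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Optimal transport maps between densities on $\R^d$ are gradients of solutions of Monge--Amp\`ere equations. The known guarantees for computing them are exponential in $d$ unless the unknown map is assumed to have special structure. We prove that the map, the optimal plan and the Wasserstein distance can be computed with error $\eps$ at a cost polynomial in both $d$ and $1/\eps$. We assume that the two densities are strongly log-concave and that the first three derivatives of their logarithms are Lipschitz continuous in the Hilbert--Schmidt norm, with constants independent of $d$. The method builds on the multigrid multilevel Picard approximations of Hutzenthaler and Nguyen \cite{HN22} for decoupled forward-backward stochastic differential equations. The main difficulty is that the Monge--Amp\`ere equation is fully nonlinear. We show that the first three derivatives of its parabolic version satisfy a closed forward-backward system, and that they obey dimension-free Lipschitz estimates.
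\end{abstract}

\noindent{\small\emph{Key words:} optimal transport, Monge--Amp\`ere equation, curse of dimensionality, multilevel Picard approximation, log-concave measure.
\emph{MSC 2020:} 49Q22, 65C05, 35K96, 60H30.}

\tableofcontents

\section{Introduction}

Let $\mu\propto e^{-V}$ and $\nu\propto e^{-W}$ be probability measures on $\R^d$ with finite second moments. There is a $\mu$-a.e.\ unique gradient $T=\nabla\phi$ of a convex function which pushes $\mu$ forward to $\nu$ \cite{Brenier,McCann}. If $X$ has law $\mu$, then $(X,T(X))$ minimizes $\E\|X-Y\|^2$ among all couplings $(X,Y)$ of $\mu$ and $\nu$. The minimum is the squared Wasserstein distance $\mathsf W_2(\mu,\nu)^2$. The potential $\phi$ solves the Monge--Amp\`ere equation
\begin{equation}\label{eq:MA}
\log\det\nabla^2\phi-W(\nabla\phi)+V=\mathrm{const}.
\end{equation}
Such maps are used throughout analysis, statistics and machine learning (see, e.g., \cite{Villani,PC}), and in many of these applications $d$ is large.

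Much work has gone into computing $T$. Grid-based solvers for \eqref{eq:MA} (see, e.g., \cite{BFO}) use a number of nodes which is exponential in $d$. Transport between finitely many sample points can be computed quickly \cite{AWR}, but the rates for recovering $T$ from samples deteriorate with the dimension \cite{HR,PNW}. Dimension-free exponents are known if the smoothness grows with $d$, with constants that may be exponential in $d$ \cite{Vacher}, or if the unknown map is assumed to lie in a small function class \cite{DNWP}. For the entropically regularized problem there are dimension-free statistical rates whose constants are exponential in the inverse regularization \cite{RS}. There are also convergence rates for Sinkhorn's algorithm with log-concave marginals \cite{CCGT}, which count exact iterations on functions of $d$ variables. Without assumptions on the marginals the problem is \#P-hard at high accuracy \cite{TSK}. Smooth strongly log-concave measures are the standard class for which sampling takes polynomial time. To our knowledge, it has been open whether optimal transport between such measures takes polynomial time as well.

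Multilevel Picard (MLP) approximations \cite{EHJK,HJKNW} have polynomial cost for many semilinear equations; see \cite{HN25,Tract} for recent work on gradient-dependent nonlinearities. Following Heinrich \cite{Heinrich}, the article \cite{HJKN} combined them with a hierarchy of time grids in order to approximate whole paths of backward stochastic differential equations. Hutzenthaler and Nguyen \cite{HN22} extended this to decoupled forward-backward stochastic differential equations (FBSDEs) by giving every Picard level its own Euler step size. The key idea of \cite{HN22} is that the error of an MLP approximation is small together with its increments. Along a path, accurate approximations are therefore needed only on coarse grids, and fine grids require only cheap approximations.

In this article we use this idea for the fully nonlinear equation \eqref{eq:MA}. There are three steps.
\begin{enumerate}[(i)]
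\item We show that the first three derivatives of the solution of a parabolic Monge--Amp\`ere equation satisfy a coupled FBSDE whose coefficients contain no martingale integrand (Lemma~\ref{lem:ito}). This avoids Malliavin weights, whose variance grows with $d$.
\item We prove that these three derivatives are Lipschitz continuous in the Hilbert--Schmidt norm, uniformly in time and dimension (Propositions~\ref{prop:third} and~\ref{prop:fourth}).
\item In \cite{HN22} the forward diffusion is given, and the multigrid approximation is the output. Here the unknown determines the diffusion coefficient, so we place the multigrid approximation inside the recursion (Proposition~\ref{prop:MLP}).
\end{enumerate}

Throughout, $\|\cdot\|$ is the square root of the sum of the squared entries of a vector, matrix or tensor, and $I$ is the identity matrix. An \emph{evaluation} is the computation of the derivatives of orders one to three of $V$ at one point and of $W$ at one point. An \emph{operation} is an arithmetic operation, a square root, a comparison of real numbers, or a draw of a standard normal variable. The spectral decomposition of a symmetric $d\times d$ matrix is charged $d^3$ operations. Our main result reads as follows.

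\begin{theorem}\label{thm:main}
Let $0<\alpha\le\beta<\infty$. For every $d\in\N$ let $\cV_d$ be the set of all $V\in C^4(\R^d,\R)$ which satisfy for all $x,y\in\R^d$, $k\in\{2,3\}$ that
\begin{equation}\label{eq:class}
\nabla V(0)=0,\qquad \alpha I\preceq\nabla^2V(x)\preceq\beta I,\qquad
\|\nabla^kV(x)-\nabla^kV(y)\|\le\beta\|x-y\|.
\end{equation}
Then there exist $\gamma\in(0,\infty)$ and three randomized algorithms with the following properties. Let $d\in\N$, $V,W\in\cV_d$, $\eps\in(0,1)$, and let $T$ be the (continuous) optimal transport map from $\mu\propto e^{-V}$ to $\nu\propto e^{-W}$. Each algorithm uses at most $\gamma\eps^{-\gamma}$ evaluations and at most $\gamma d^5\eps^{-\gamma}$ operations, and
\begin{enumerate}[(i)]
\item the first, given $x\in\R^d$, returns $\widehat T_\eps(x)$ with
$\bigl(\E\|\widehat T_\eps(x)-T(x)\|^2\bigr)^{1/2}\le\eps(\sqrt d+\|x\|)$,
\item the second returns a pair whose law has $\mathsf W_2$-distance at most $\eps\sqrt d$ from the optimal plan, and
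\item the third returns $\widehat{\mathsf W}_\eps$ with
$\bigl(\E|\widehat{\mathsf W}_\eps-\mathsf W_2(\mu,\nu)|^2\bigr)^{1/2}\le\eps\sqrt d$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is a consequence of Theorem~\ref{thm:flow} and Proposition~\ref{prop:conv} below. Replacing $\eps$ by $\eps/(\sqrt d+\|x\|)$ gives absolute error $\eps$ at a cost polynomial in $d$, $\|x\|$ and $1/\eps$. Access to $\nabla V$ and $\nabla W$ alone is enough for polynomial cost; see Remark~\ref{rem:grad}.

All assumptions concern the data, and none concerns $T$. The condition $\nabla V(0)=0$ is a normalization, since translating a marginal only translates the map. The case $k=2$ of \eqref{eq:class} is known from the sampling literature \cite{CG}. After a translation, \eqref{eq:class} holds with dimension-free constants for
\[
V(x)=\tfrac12\|x\|^2+\sum_{i=1}^m\psi_i(\langle a_i,x\rangle)
\]
if the $\psi_i\in C^4$ are convex with uniformly bounded derivatives of orders two to four and $\sum_ia_ia_i^\top\preceq cI$. Indeed, $\|\sum_i\lambda_ia_i^{\otimes k}\|\le c^{k/2}\|\lambda\|$ for all $\lambda\in\R^m$. This covers posteriors of logistic regression with a design matrix of bounded operator norm. The exponent $\gamma$ obtained from our proof is large and depends on $\alpha$ and $\beta$. We make no claim for potentials which satisfy only the Hessian bounds in \eqref{eq:class}.

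We now describe the method informally. The map $T$ is the limit of $\nabla u(t,\cdot)$ as $t\to\infty$, where
\begin{equation}\label{eq:flow0}
\partial_tu=\log\det\nabla^2u-W(\nabla u)+V.
\end{equation}
The convergence is exponential, so $t$ of order $\log(1/\eps)$ suffices. Consider the diffusion generated by the linearization of \eqref{eq:flow0}. Along this diffusion the drift of $\nabla u$ is explicit, the drift of $\nabla^2u$ contains $\nabla^3u$, and the drift of $\nabla^3u$ contains $\nabla^4u$. The terms with $\nabla^4u$ cancel if $\nabla^3u$ is applied to suitably transported vectors, and the transport turns out to be bounded on every path. On a short time interval we thus obtain a system of the form
\[
dU_s=b(s,U_s,M_s)\,ds+\varsigma(s,U_s,M_s)\,dB_s,\qquad M_s=\E[G(U_\tau)\mid\cF_s].
\]
If $\Xi_j$ approximates $G(U_\tau)$ with error $2^{-j}$ and $\Xi_0=0$, then
\begin{equation}\label{eq:tele}
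M_s\approx\sum_{j=1}^{k-1}\E[\Xi_j-\Xi_{j-1}\mid\cF_s].
\end{equation}
The $j$-th summand is a martingale of size $2^{-j}$. Freezing it on a grid with $n$ points therefore causes an error of only $2^{-j}n^{-1/2}$. This estimate takes the place of the H\"older estimates of \cite{HN22}. The number of grid points and samples for the $j$-th summand can then depend on $k-j$ alone. Each short interval multiplies the cost by a constant, and logarithmically many intervals give a polynomial.

Several ingredients come from earlier work. The flow \eqref{eq:flow0} is studied in \cite{Kitagawa,Berman,DKPS}. Control representations of Monge--Amp\`ere equations go back to Krylov and Gaveau \cite{KrylovC,Gaveau}. Our Hessian bounds are parabolic versions of Caffarelli's \cite{Caffarelli}. The diffusion is that of the Hessian metric studied by Kolesnikov \cite{Kolesnikov}. Proposition~\ref{prop:third} is an estimate of Calabi type \cite{Calabi}; for dimension-free third-order estimates in the elliptic case see Klartag and Kolesnikov \cite{KK}. Differentiating a fully nonlinear equation to obtain a quasilinear system is classical, and so is solving a coupled FBSDE on successive short intervals \cite{Delarue}. A related multilevel treatment of an expensive drift coefficient appears in \cite{Jacot}.

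Section~\ref{sec:exist} constructs the flow. Section~\ref{sec:reg} contains the forward-backward system and the dimension-free estimates. Section~\ref{sec:MLP} analyzes the MLP approximations on one short interval, and Section~\ref{sec:cost} joins the intervals and proves Theorem~\ref{thm:main}.

\section{Existence of solutions to parabolic Monge--Amp\`ere equations}\label{sec:exist}

This section constructs the flow as the value function of a convex control problem. We switch the data on gradually, so that only interior regularity theory is needed.

\begin{setting}\label{set:data}
Let $0<\alpha\le\beta$, $\kappa=\beta/\alpha$, $d\in\N$, and let $V,W\in\cV_d$ satisfy $V(0)=W(0)=0$. Let $w(x)=\sqrt d+\|x\|$, let $\chi(t)=\min\{1,\max\{0,t-2\}\}$, and let $V^t,W^t\in\cV_d$ be given by
\[
V^t=\chi(t)V+(1-\chi(t))\tfrac\alpha2\|\cdot\|^2,\qquad
W^t=\chi(t)W+(1-\chi(t))\tfrac\alpha2\|\cdot\|^2.
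\]
The letter $C$ denotes finite constants which depend only on $\alpha$ and $\beta$.
\end{setting}

\begin{proposition}\label{prop:exist}
Assume Setting~\ref{set:data}. Then there exists $u\colon[0,\infty)\times\R^d\to\R$ such that
\begin{enumerate}[(i)]
\item $u$, $\nabla u$, $\nabla^2u$, $\nabla^3u$ are of class $C^{1,2}$, the function $\partial_t\nabla u$ is of class $C^{1,2}$ on $(3,\infty)\times\R^d$, and
\begin{equation}\label{eq:flow}
\partial_tu=\log\det\nabla^2u-W^t(\nabla u)+V^t,
\end{equation}
\item $u(t,x)=\frac12\|x\|^2$ for $t\le2$, and $\kappa^{-1/2}I\preceq\nabla^2u\preceq\kappa^{1/2}I$ everywhere, and
\item locally uniformly in $t$, the gradient $\nabla u$ grows at most linearly in $x$ and $\nabla^3u$ grows at most polynomially in $x$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
In this proof the constants $c$ may depend on $d$ and on an upper bound for $t$. Let $\Sigma$ be the convex set of symmetric matrices $\sigma$ with $\kappa^{-1/4}I\preceq\sigma\preceq\kappa^{1/4}I$. Let $L^t$ be the Legendre transform of $W^t$. It satisfies $L^t\ge L^t(0)=0$ and $\beta^{-1}I\preceq\nabla^2L^t\preceq\alpha^{-1}I$. Fix a $d$-dimensional Brownian motion $B$. A control is a progressively measurable, square integrable process $(b,\sigma)$ with values in $\R^d\times\Sigma$. Define
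\begin{equation}\label{eq:value}
u(t,x)=\inf_{(b,\sigma)}\E\Bigl[\int_0^t\bigl(V^{t-s}(X_s)+L^{t-s}(b_s)-2\log\det\sigma_s-d\bigr)ds+\tfrac12\|X_t\|^2\Bigr],
\end{equation}
where $X_0=x$ and $dX=-b\,ds+\sqrt2\,\sigma\,dB$. The integrand is bounded below, and the control $(0,I)$ gives an upper bound. Hence $|u(t,x)|\le c(1+\|x\|^2)$. Let
\[
F(H)=\min_{\sigma\in\Sigma}\bigl[\tr(\sigma^2H)-2\log\det\sigma-d\bigr].
\]
This function is concave and uniformly elliptic. If $\kappa^{-1/2}I\preceq H\preceq\kappa^{1/2}I$, then the minimum is attained at $H^{-1/2}$ and equals $\log\det H$. We use three standard results, in which H\"older norms are parabolic.
\begin{enumerate}[(a)]
\item The value function \eqref{eq:value} is continuous, satisfies the dynamic programming principle, and is a viscosity solution of $\partial_tu=F(\nabla^2u)-W^t(\nabla u)+V^t$. See \cite[Chapters~IV and~V]{FS} and, for unbounded controls with quadratic costs, \cite{DL}.
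\item If $F$ is concave and uniformly elliptic, then there is $\theta\in(0,1)$ with the following property. Every viscosity solution of $\partial_tu=F(\nabla^2u)+f$ in a unit cylinder, with $f\in C^\theta$, belongs to $C^{2+\theta}$ in the half cylinder, with norm at most $c(1+\sup|u|+\|f\|_{C^\theta})$. See \cite{Wang}.
\item The same interior estimate holds for linear uniformly parabolic equations with $C^\theta$ coefficients. Its constant depends only on $d$, $\theta$, the ellipticity and the $C^\theta$ norm of the coefficients. See \cite[Chapter~8]{KrylovH}.
\end{enumerate}

First we bound $\Delta=u(t,x+h)+u(t,x-h)-2u(t,x)$ for $h\in\R^d$. Let $\rho=\sqrt{\alpha\beta}$ and $\xi_s=e^{-\rho s}h$. If $(b,\sigma)$ is a control for $x$, then the controls $(b\pm\rho\xi,\sigma)$ for $x\pm h$ have states $X\pm\xi$. Therefore
\[
\Delta\le\int_0^t\Bigl(\beta+\frac{\rho^2}{\alpha}\Bigr)\|\xi_s\|^2ds+\|\xi_t\|^2
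=\sqrt\kappa\bigl(\|h\|^2-\|\xi_t\|^2\bigr)+\|\xi_t\|^2\le\sqrt\kappa\,\|h\|^2.
\]
Conversely, take controls $(b^\pm,\sigma^\pm)$ for $x\pm h$ and use their average for $x$. Put $\xi=(X^+-X^-)/2$ and $\zeta=(b^+-b^-)/2$. Since $-\log\det$ is convex, the second difference of the three costs is at least
\[
\E\Bigl[\int_0^t\bigl(\alpha\|\xi_s\|^2+\beta^{-1}\|\zeta_s\|^2\bigr)ds+\|\xi_t\|^2\Bigr]
\ge\kappa^{-1/2}\,\E\Bigl[2\int_0^t\langle\xi_s,\zeta_s\rangle ds+\|\xi_t\|^2\Bigr]
\ge\kappa^{-1/2}\|h\|^2.
\]
The last step is It\^o's formula for $\|\xi\|^2$. Hence $\Delta\ge\kappa^{-1/2}\|h\|^2$. Thus $u(t,\cdot)$ is $C^{1,1}$, its Hessian obeys the bounds in (ii), and $\|\nabla u\|\le c(1+\|x\|)$. For $t\le2$ the function $\frac12\|x\|^2$ is a classical solution of the equation in (a). It\^o's formula and the feedback control $(\alpha X,I)$ show that it equals $u$ there.

Next, apply the dynamic programming principle on an interval of length $r\le1$. The control $(0,I)$ and the upper Hessian bound give $u(t+r,x)\le u(t,x)+cr(1+\|x\|^2)$. Convexity of $u(t,\cdot)$ and the inequality $L^s(b)-\langle b,p\rangle\ge-W^s(p)$ give $u(t+r,x)\ge u(t,x)-cr(1+\|x\|^2)$. By interpolation with the Hessian bound, $\nabla u$ is $\frac12$-H\"older continuous in $t$ with constant $c(1+\|x\|^2)$.

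Consequently the $C^\theta$ norm of $f=V^t-W^t(\nabla u)$ on the unit cylinder at $(t,x)$ grows polynomially in $x$. By (a) and (b), the same holds for the $C^{2+\theta}$ norm of $u$, and $u$ solves \eqref{eq:flow} classically. Spatial difference quotients of $u$ solve linear uniformly parabolic equations whose coefficients and right-hand sides have polynomially growing $C^\theta$ norms. Apply (c) after rescaling a cylinder of radius $(2+\|x\|)^{-m}$, with $m$ so large that the rescaled coefficients are bounded in $C^\theta$. This shows that $\nabla u$ is locally $C^{2+\theta}$ and proves (iii). Since $V,W\in C^4$, two further applications of (c) to spatial difference quotients show that $\nabla^2u$ and $\nabla^3u$ are locally $C^{2+\theta}$. For $t>3$ the data do not depend on $t$, and (c) applies to temporal difference quotients of $\nabla u$. This proves (i).
\end{proof}

\section{Dimension-free regularity of solutions to parabolic Monge--Amp\`ere equations}\label{sec:reg}

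The regularity theory used above gives constants that depend on $d$. Here we derive the forward-backward system and use it to prove estimates which do not.

By a tensor we mean an element $S$ of $\R^{d\times d\times d}$, viewed as a trilinear form. We write $S_v$ for the matrix $S(v,\cdot,\cdot)$ and $S[B_1,B_2,B_3]$ for the form $(v,y,z)\mapsto S(B_1v,B_2y,B_3z)$. Singling out one index turns $S$ into a $d\times d^2$ matrix, called a flattening. For a matrix, $|\cdot|$ is the operator norm. For a tensor, $|\cdot|$ is the largest operator norm of its three flattenings. In both cases $\|\cdot\|\le\sqrt d\,|\cdot|$. A symmetric tensor satisfies $|S|=\sup_{\|v\|=1}\|S_v\|$, so $|\nabla^3V|\le\beta$ for $V\in\cV_d$. Let
\[
Q_2(S)_{ij}=\sum_{a,b}S_{iab}S_{jab},\qquad
Q_3(S)_{ijk}=\sum_{a,b,c}S_{iab}S_{jbc}S_{kca}.
\]

\begin{lemma}\label{lem:tensor}
Let $\varrho\ge1$ and let $\psi\colon\R\to\R$ be Lipschitz continuous.
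\begin{enumerate}[(i)]
\item On the set where all arguments have $|\cdot|\le\varrho$, the expressions $B_1B_2$, $S[B_1,B_2,B_3]$, $Q_2(S)$ and $Q_3(S)$ are Lipschitz continuous for $\|\cdot\|$, with constants depending only on $\varrho$. The first three have $|\cdot|\le\varrho^4$.
\item Symmetric matrices satisfy $\|\psi(B)-\psi(B')\|\le\operatorname{Lip}(\psi)\|B-B'\|$. If $\psi$ is odd, the same holds for the map $\psi^\circ$ which applies $\psi$ to the singular values of a rectangular matrix.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tensor}]
The expressions in (i) come from multilinear maps. It suffices to bound $\|\cdot\|$ of each such map by $\|\cdot\|$ of any one argument times $|\cdot|$ of the others. For matrix products this is standard. If $\mathsf S$ is the first flattening of $S$, then $Q_2(S)=\mathsf S\mathsf S^\top$, and the first flattening of $S[B_1,B_2,B_3]$ is $B_1^\top\mathsf S(B_2\otimes B_3)$. The other flattenings are analogous. This settles the first three expressions. To form $\sum S_{iab}S'_{jbc}S''_{kca}$ from $S$, apply first a flattening of $S'$, which replaces the index $b$ by $(j,c)$, and then a flattening of $S''$, which replaces $(c,a)$ by $k$. The result has norm at most $\|S\|\,|S'|\,|S''|$. Cyclic symmetry gives the other two bounds.

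For (ii), let $(\lambda_i,v_i)$ and $(\lambda'_j,v'_j)$ be orthonormal eigensystems of $B$ and $B'$. Then
\[
\|\psi(B)-\psi(B')\|^2=\sum_{i,j}|\psi(\lambda_i)-\psi(\lambda'_j)|^2\langle v_i,v'_j\rangle^2\le\operatorname{Lip}(\psi)^2\|B-B'\|^2.
\]
For the last claim apply this to the symmetric block matrix with off-diagonal blocks $B$ and $B^\top$.
\end{proof}

\begin{setting}\label{set:FB}
Assume Setting~\ref{set:data}, let $u$ be as in Proposition~\ref{prop:exist}, and write
\[
p=\nabla u,\qquad H=\nabla^2u,\qquad S=\nabla^3u,\qquad A=H^{-1},\qquad\sigma=H^{-1/2}.
\]
Let $e_1,\dots,e_d$ be the columns of $\sigma$ and let $S^i=S_{e_i}$. Let $V',V'',V'''$ denote the derivatives of $V^t$ at $x$, and let $W',W'',W'''$ denote those of $W^t$ at $p$. Let $B$ be a $d$-dimensional Brownian motion. For given $t>0$, $x\in\R^d$ let $(X_s,J_s)_{s\in[0,t]}$ solve $X_0=x$, $J_0=I$ and
\begin{equation}\label{eq:forward}
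dX=-W'\,ds+\sqrt2\,\sigma\,dB,\qquad
dJ=-W''HJ\,ds-\frac1{\sqrt2}\sum_{i=1}^dAS^iJ\,dB^i.
\end{equation}
Along this process all functions of time and space are taken at $(t-s,X_s)$. Let $Y=(p,H,S[J,J,J])$ and let $f=(f_1,f_2,f_3)$ be given by
\begin{equation}\label{eq:f}
\begin{split}
f_1&=V',\qquad f_2=V''-HW''H-Q_2(S[I,\sigma,\sigma]),\\
f_3&=V'''[J,J,J]-W'''[HJ,HJ,HJ]+\tfrac12Q_3(S[J,\sigma,\sigma]).
\end{split}
\end{equation}
\end{setting}

The equation for $X$ has locally Lipschitz coefficients of linear growth. It therefore has a unique strong solution, and $\sup_{s\le t}\|X_s\|$ has all moments. The equation for $J$ is linear, and its diffusion coefficient is the tensor $-S[\sigma,A,J]/\sqrt2$. Lemma~\ref{lem:tensor} and \eqref{eq:class} give the following statement, in which $x,J,p,H,S$ are independent variables.

\begin{corollary}\label{cor:lip}
For $\varrho\ge1$ let $\cK_\varrho$ be the set of all $(x,J,p,H,S)$ such that $H$ is symmetric, $\kappa^{-1/2}I\preceq H\preceq\kappa^{1/2}I$ and $|J|,|S|\le\varrho$. There is $c$, depending only on $\alpha,\beta,\varrho$, such that the coefficients in \eqref{eq:forward}, the functions in \eqref{eq:f} and $S[J,J,J]$ are $c$-Lipschitz on $\cK_\varrho$ for $\|\cdot\|$ and have norms at most $c(\sqrt d+\|x\|+\|p\|)$ there.
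\end{corollary}

\begin{lemma}[A closed forward-backward system]\label{lem:ito}
Assume Setting~\ref{set:FB} and let $g=Q_2(S[I,\sigma,\sigma])$. Then
\begin{enumerate}[(i)]
\item the process $Y_s+\int_0^sf\,dr$ is a local martingale,
\item it holds that $d(J^\top HJ)=-J^\top\bigl(V''+HW''H+\frac12g\bigr)J\,ds$, and
\item it holds a.s.\ for all $s\in[0,t]$ that $|J_s|\le\sqrt\kappa\,e^{-\alpha s}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ito}]
Let $R_{v,y}$ be the matrix $\nabla^4u(v,y,\cdot,\cdot)$, and let $Q(v,y,z)=\tr(AS_vAS_yAS_z)$. The tensor $Q$ is symmetric, $Q[J,J,J]=Q_3(S[J,\sigma,\sigma])$, and $\langle v,gy\rangle=\tr(AS_vAS_y)$. The identities $S_vy=S_yv$ and $\sum_ie_ie_i^\top=A$ imply
\begin{equation}\label{eq:sym}
g=\sum_iS^iAS^i,\qquad Q_v=\sum_iS^iAS_vAS^i=\sum_iS^iAS_{AS_ve_i}.
\end{equation}
Let $\cD=\partial_t-\sum_{a,b}A_{ab}\partial_a\partial_b+\langle W',\nabla\rangle$. By It\^o's formula every $C^{1,2}$ function $\Psi$ satisfies
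\[
d\Psi=-\cD\Psi\,ds+\sqrt2\sum_i\partial_{e_i}\Psi\,dB^i
\]
along the process. Differentiating \eqref{eq:flow} once, twice and three times gives
\begin{equation}\label{eq:DS}
\begin{split}
\cD p&=V',\qquad\cD H=V''-HW''H-g,\\
(\cD S)(v,y,z)&=V'''(v,y,z)-W'''(Hv,Hy,Hz)+2Q(v,y,z)\\
&\quad-\sum_{\mathrm{cyc}}\bigl[S(W''Hv,y,z)+\tr(AS_vAR_{y,z})\bigr],
\end{split}
\end{equation}
where the sum runs over the three cyclic permutations of $(v,y,z)$. The first line proves (i) for $p$ and $H$.

Now let $v,y,z$ be the images of three fixed vectors under $J$. Then
\begin{equation}\label{eq:dv}
dv=-W''Hv\,ds-\frac1{\sqrt2}\sum_iAS_ve_i\,dB^i,
\end{equation}
and likewise for $y$ and $z$. The drift of $S(v,y,z)$ consists of $-(\cD S)(v,y,z)$ and of the cyclic sums of three further terms:
\begin{itemize}
\item the drift of $v$ contributes $-S(W''Hv,y,z)$,
\item the covariation of $S$ and $v$ contributes $-\sum_i\langle e_i,R_{y,z}AS_ve_i\rangle=-\tr(AS_vAR_{y,z})$, and
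\item the covariation of $v$ and $y$ contributes $\frac12\sum_iS(AS_ve_i,AS_ye_i,z)=\frac12Q(v,y,z)$.
\end{itemize}
The first two cancel the cyclic sum coming from \eqref{eq:DS}. The total coefficient of $Q$ is $-2+\frac32=-\frac12$. This proves (i).

The coefficient of $dB^i$ in $d(J^\top HJ)$ is $(\sqrt2-2/\sqrt2)J^\top S^iJ=0$. By \eqref{eq:sym}, the drift is
\[
J^\top\bigl[(-V''+HW''H+g)-2HW''H-2g+\tfrac12g\bigr]J.
\]
The four summands come from the drift of $H$, the drift of $J$, the covariations of $J$ with $H$, and the covariation of $J$ with itself. This proves (ii). Finally, $g\succeq0$ and $V''+HW''H\succeq\alpha(I+H^2)\succeq2\alpha H$. Hence $J_s^\top H_sJ_s\preceq e^{-2\alpha s}H_0$, and the Hessian bounds give (iii).
\end{proof}

The next proof rests on a sum of squares, which reflects the nonpositive curvature of the cone of positive definite matrices.

\begin{proposition}[Third derivatives]\label{prop:third}
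Assume Setting~\ref{set:FB}. Then $|S(t,x)|\le C$ for all $t,x$. Consequently $\|H(t,x)-H(t,x')\|\le C\|x-x'\|$ for all $t,x,x'$, and a.s.\ $|J_s^{-1}|\le C$ for all $s\le\min\{1,t\}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:third}]
We keep the notation of the previous proof. Fix a unit vector $v_0$ and put
\[
v=Jv_0,\qquad N=S_v,\qquad Z^i=R_{v,e_i}-\tfrac12S_{ANe_i},\qquad K=HW'''_{Hv}H-V'''_v.
\]
The last three are symmetric matrices. By \eqref{eq:dv}, the martingale part of $N$ is $\sqrt2\sum_iZ^idB^i$. As before, the drift of $v$ and the covariation of $S$ with $v$ cancel one of the three cyclic terms in \eqref{eq:DS}. The remaining drift of $N$ is
\[
K+HW''N+NW''H+\sum_i\bigl(S^iAR_{v,e_i}+R_{v,e_i}AS^i\bigr)-2Q_v.
\]
Substituting $R_{v,e_i}=Z^i+\frac12S_{ANe_i}$ and using \eqref{eq:sym}, we obtain
\begin{equation}\label{eq:dN}
dN=\Bigl[K+HW''N+NW''H+\sum_i\bigl(S^iAZ^i+Z^iAS^i-S^iANAS^i\bigr)\Bigr]ds+\sqrt2\sum_iZ^idB^i.
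\end{equation}
It\^o's formula for the matrix inverse and \eqref{eq:DS} give
\begin{equation}\label{eq:dA}
dA=\bigl(AV''A-W''+AgA\bigr)ds-\sqrt2\sum_iAS^iA\,dB^i.
\end{equation}
Write $\tilde N=\sigma N\sigma$, and define $\tilde S^i,\tilde Z^i,\tilde K$ in the same way. Put $\tilde V=\sigma V''\sigma$ and $\tilde W=\sigma^{-1}W''\sigma^{-1}$. Consider $q=\tr(ANAN)=\|\tilde N\|^2$. The trace of a product of three symmetric matrices does not depend on their order. Hence \eqref{eq:dA} and \eqref{eq:dN} show that the drift of $q$ equals
\begin{align*}
&2\tr\Bigl(\bigl(\tilde V-\tilde W+\textstyle\sum_i(\tilde S^i)^2\bigr)\tilde N^2\Bigr)\\
&\quad+2\tr(\tilde K\tilde N)+4\tr(\tilde W\tilde N^2)
+2\sum_i\bigl[2\tr(\tilde S^i\tilde Z^i\tilde N)-\tr(\tilde S^i\tilde N\tilde S^i\tilde N)\bigr]\\
&\quad+2\sum_i\bigl[\tr(\tilde S^i\tilde N\tilde S^i\tilde N)+\|\tilde Z^i\|^2-4\tr(\tilde S^i\tilde Z^i\tilde N)\bigr].
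\end{align*}
The three lines come from the drift of $A$, the drift of $N$ and the covariations. Their sum is
\begin{equation}\label{eq:squares}
2\tr\bigl((\tilde V+\tilde W)\tilde N^2\bigr)+2\tr(\tilde K\tilde N)+2\sum_i\|\tilde Z^i-\tilde S^i\tilde N\|^2.
\end{equation}
We have $\tilde V+\tilde W\succeq\alpha(A+H)\succeq2\alpha I$. Moreover, $|V'''|,|W'''|\le\beta$ and Lemma~\ref{lem:ito}(iii) imply $\|\tilde K\|\le Ce^{-\alpha s}$. Thus \eqref{eq:squares} is at least
\[
4\alpha\|\tilde N\|^2-2\|\tilde K\|\,\|\tilde N\|\ge-\frac{\|\tilde K\|^2}{4\alpha}\ge-Ce^{-2\alpha s}.
\]
The variable $\sup_{s\le t}q_s$ is integrable by Proposition~\ref{prop:exist}(iii). Localization and dominated convergence therefore give $q_0\le\E q_t+C$. Since $S(0,\cdot)=0$, we have $q_t=0$. Hence $\|S_{v_0}(t,x)\|\le C$, which proves the first two claims. It follows that $|g|\le C$. Lemma~\ref{lem:ito}(ii) then gives $J_s^\top H_sJ_s\succeq e^{-Cs}H_0$, which proves the last claim.
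\end{proof}

\begin{proposition}[Fourth derivatives]\label{prop:fourth}
Assume Setting~\ref{set:FB}. Then it holds for all $t,x,x'$ that $\|S(t,x)-S(t,x')\|\le C\|x-x'\|$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:fourth}]
We may assume $t>2$. Solve \eqref{eq:forward} on $[0,1]$ from $x$ and from $x'$ with the same Brownian motion. Let $\delta$ denote the difference of a quantity along the two solutions, and put $h=\|x-x'\|$. By Lemma~\ref{lem:ito} and Proposition~\ref{prop:third}, both solutions stay in $\cK_C$, so Corollary~\ref{cor:lip} applies. The equation for $X$ has $C$-Lipschitz coefficients. Hence
\begin{equation}\label{eq:dX}
\E\|\delta X_s\|^2\le Ch^2,\qquad\|\delta p\|+\|\delta H\|\le C\|\delta X\|.
\end{equation}
The diffusion coefficient of $H$ is the tensor $\sqrt2\,P$, where $P=S[\sigma,I,I]$. It\^o's formula for $\|\delta H\|^2$ gives
\[
2\,\E\int_0^1\|\delta P\|^2ds\le\E\|\delta H_1\|^2+2\,\E\int_0^1\|\delta H\|\,\|\delta f_2\|\,ds.
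\]
Here $\|\delta f_2\|\le C(\|\delta X\|+\|\delta S\|)$. Since $S=P[\sigma^{-1},I,I]$, we also have $\|\delta S\|\le C(\|\delta P\|+\|\delta X\|)$. The finite number $a=\E\int_0^1\|\delta S\|^2ds$ thus satisfies $a\le Ch^2+Ch\sqrt a$. Therefore
\begin{equation}\label{eq:energy}
\E\int_0^1\|\delta S\|^2ds\le Ch^2.
\end{equation}
The coefficients of the two equations for $J$ differ by at most $C(\|\delta J\|+\|\delta X\|+\|\delta S\|)$. Gronwall's lemma, \eqref{eq:dX} and \eqref{eq:energy} yield $\E\|\delta J_s\|^2\le Ch^2$ for $s\le1$.

The third component of the local martingale in Lemma~\ref{lem:ito}(i) is bounded, so it is a martingale. For every $s\in[0,1]$ we obtain
\begin{align*}
\|S(t,x)-S(t,x')\|&\le\E\bigl\|\delta(S[J,J,J])_s\bigr\|+\E\int_0^s\|\delta f_3\|\,dr
\le C\,\E\|\delta S_s\|+Ch.
\end{align*}
Integrating over $s\in[0,1]$ and using \eqref{eq:energy} proves the claim.
\end{proof}

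\begin{proposition}[Convergence to the transport map]\label{prop:conv}
Assume Setting~\ref{set:FB}. Then the optimal transport map $T$ from $\mu\propto e^{-V}$ to $\nu\propto e^{-W}$ is $\sqrt\kappa$-Lipschitz, and it holds for all $t,x$ that
\[
\|p(t,x)\|\le Cw(x),\qquad\|p(t,x)-T(x)\|\le Ce^{-\alpha t/2}w(x).
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:conv}]
The drift of $\langle X,p\rangle$ is $2d-\langle W',p\rangle-\langle X,V'\rangle$, and $p(0,y)=y$. Hence
\begin{equation}\label{eq:moment}
\E\|X_t\|^2+\alpha\,\E\int_0^t\bigl(\|X_s\|^2+\|p_s\|^2\bigr)ds\le2dt+\langle x,p(t,x)\rangle.
\end{equation}
Lemma~\ref{lem:ito}(i) gives $p(t,x)=\E[X_t+\int_0^tV'ds]$. With \eqref{eq:moment} for $x=0$, this shows $\|p(t,0)\|\le C\sqrt d$ for $t\le5$.

Let $\dot p=\partial_tp$. By \eqref{eq:DS} we have $\langle\dot p,v\rangle=\langle V'-HW',v\rangle+\tr(AS_v)$ for all $v$. Proposition~\ref{prop:third} thus gives $\|\dot p\|\le C(\sqrt d+\|x\|+\|p\|)$. For times larger than $3$ we have $\cD\partial_tu=0$, and differentiating in space gives
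\[
\langle\cD\dot p,v\rangle=-\tr(AS_vA\nabla\dot p)-\langle\dot p,W''Hv\rangle.
\]
By \eqref{eq:dv}, these two terms are cancelled by the covariation of $\dot p$ with $J$ and by the drift of $J$. So $J^\top\dot p$ is a local martingale while $t-s>3$. It is a martingale because $J$ is bounded and $\dot p$ grows linearly. Let $t\ge5$ and average the identity $\dot p(t,x)=\E[J_s^\top\dot p_s]$ over $s\in[t-5,t-4]$. Lemma~\ref{lem:ito}(iii) and \eqref{eq:moment} give
\begin{equation}\label{eq:pdot}
\|\dot p(t,x)\|\le Ce^{-\alpha t}\bigl(dt+\|x\|\,\|p(t,x)\|\bigr)^{1/2}.
\end{equation}
Integrating \eqref{eq:pdot} for $x=0$ shows $\sup_t\|p(t,0)\|\le C\sqrt d$, and hence $\|p(t,x)\|\le Cw(x)$. Inserting this in \eqref{eq:pdot} shows that $p(t,\cdot)$ converges at the claimed rate to a map $T$.

The Hessians $H(t,\cdot)$ are uniformly bounded and uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, $u(t,\cdot)-u(t,0)$ therefore converges locally in $C^2$ to a function $\phi$ with $\nabla\phi=T$ and $\kappa^{-1/2}I\preceq\nabla^2\phi\preceq\kappa^{1/2}I$. By \eqref{eq:pdot}, $\partial_tu(t,x)-\partial_tu(t,0)\to0$. Thus $\phi$ solves \eqref{eq:MA}. The map $T$ is a $C^1$ diffeomorphism of $\R^d$, and the change of variables formula shows that it pushes $\mu$ forward to $\nu$. As the gradient of a convex function, it is the optimal map.
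\end{proof}

\section{Error estimates for multigrid MLP approximations of coupled FBSDEs}\label{sec:MLP}

This section is independent of the previous two. It treats a coupled FBSDE on a short interval whose terminal function is available only through randomized approximations. Proposition~\ref{prop:MLP} shows that the initial value can be approximated with the same cost exponent as the terminal function. For a random variable $Z$ we write $\|Z\|_2=(\E\|Z\|^2)^{1/2}$.

\begin{setting}\label{set:MLP}
Let $\Lambda,\mathfrak A\ge1$, $\omega>0$, $\tau=10^{-4}\Lambda^{-4}$, and let $\cU,\cM$ be Euclidean spaces. Let $b$ and $\varsigma$ be functions on $[0,\tau]\times(\cU\times\cM)$ with values in $\cU$ and $\cU^d$. Assume for $\varphi\in\{b,\varsigma\}$ and all $s,s',z,z'$ that
\begin{equation}\label{eq:coef}
\|\varphi(s,z)\|\le\Lambda(\omega+\|z\|),\qquad
\|\varphi(s,z)-\varphi(s',z')\|\le\Lambda\|z-z'\|+\Lambda|s-s'|(\omega+\|z\|).
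\end{equation}
Let $G\colon\cU\to\cM$ be $\Lambda$-Lipschitz with $\|G(0)\|\le\Lambda\omega$. Let $B$ be a $d$-dimensional Brownian motion with augmented natural filtration $(\cF_s)$. Let $(U,M)$ be a continuous adapted process with deterministic $U_0$, $\|U_0\|\le\omega$, $\sup_s\|U_s\|_2<\infty$ and
\begin{equation}\label{eq:FBSDE}
dU_s=b(s,U_s,M_s)\,ds+\varsigma(s,U_s,M_s)\,dB_s,\qquad M_s=\E[G(U_\tau)\mid\cF_s].
\end{equation}
A step is one computation of $(b,\varsigma)$, one draw of a Gaussian vector in $\R^d$, one product of $\varsigma$ with a vector, or one vector addition or scalar multiplication. For every $k\in\N$ let $\widehat G_k$ be a randomized procedure which costs at most $\mathfrak A\,1024^k$ steps and satisfies for all $y\in\cU$ that
\begin{equation}\label{eq:oracle}
\|\widehat G_k(y)-G(y)\|_2\le2^{-k}(\omega+\|y\|).
\end{equation}
Let $\grid_k=\{i\tau16^{-k}\colon0\le i\le16^k\}$ and $\lfloor s\rfloor_k=\max(\grid_k\cap[0,s])$. Define randomized functionals $\Xi_k$ of the path $B$ by $\Xi_0=0$ and, for $k\in\N$, as follows. For $1\le j<k$, $r\in\grid_{k-j}\setminus\{\tau\}$, $1\le i\le16^{k-j}$ let $B^{j,r,i}$ agree with $B$ on $[0,r]$ and continue with fresh Brownian increments. For $s\in[0,\tau)$ let
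\begin{equation}\label{eq:Mhat}
\widehat M^k_s=\sum_{j=1}^{k-1}\frac1{16^{k-j}}\sum_{i=1}^{16^{k-j}}
\Bigl[\Xi_j\bigl(B^{j,\lfloor s\rfloor_{k-j},i}\bigr)-\Xi_{j-1}\bigl(B^{j,\lfloor s\rfloor_{k-j},i}\bigr)\Bigr],
\end{equation}
where each bracket is computed once per triple $(j,r,i)$. Let $\widehat U^k_0=U_0$ and
\begin{equation}\label{eq:Euler}
d\widehat U^k_s=b\bigl(\lfloor s\rfloor_k,\widehat U^k_{\lfloor s\rfloor_k},\widehat M^k_s\bigr)ds
+\varsigma\bigl(\lfloor s\rfloor_k,\widehat U^k_{\lfloor s\rfloor_k},\widehat M^k_s\bigr)dB_s,
\qquad\Xi_k(B)=\widehat G_k(\widehat U^k_\tau).
\end{equation}
Every call of $\Xi_j$ or $\widehat G_k$ uses fresh internal randomness.
\end{setting}

The process $\widehat M^k$ is constant between the points of $\grid_k$, so \eqref{eq:Euler} is an Euler scheme. Since $\grid_j\cup\grid_{k-j}\subseteq\grid_k$, induction shows that $\Xi_k$ reads its argument only on $\grid_k$.

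\begin{proposition}\label{prop:MLP}
Assume Setting~\ref{set:MLP}. Then there is an absolute constant $c_1$ such that for all $k\in\N$
\begin{enumerate}[(i)]
\item it holds that $\|\Xi_k(B)-M_\tau\|_2\le5\Lambda2^{-k}\omega$,
\item it holds that $\|\widehat M^k_0-M_0\|_2\le40\Lambda2^{-k}\omega$, and
\item computing $\Xi_k(B)$ or $\widehat M_0^k$ takes at most $c_1\mathfrak A\,1024^k$ steps.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:MLP}]
First we bound the exact solution. Let $a=\sup_s\|U_s\|_2$. Then $\|M_s\|_2\le\Lambda(\omega+a)$. By \eqref{eq:coef} and the It\^o isometry, $a\le\omega+4\sqrt\tau\Lambda^2(\omega+a)$. Since $\sqrt\tau\Lambda^2=1/100$, it follows that
\begin{equation}\label{eq:apriori}
\|U_s\|_2\le2\omega,\qquad\|M_s\|_2\le3\Lambda\omega,\qquad
\|U_s-U_{\lfloor s\rfloor_k}\|_2\le12\Lambda^2\sqrt\tau\,4^{-k}\omega\le4^{-k}\omega.
\end{equation}
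In particular the bound in (i) holds for $k=0$. Let $k\in\N$ and assume that it holds for all smaller indices.

For $1\le j<k$ put $\Delta_j=\Xi_j(B)-\Xi_{j-1}(B)$ and $N^j_s=\E[\Delta_j\mid\cF_s]$. The induction hypothesis gives
\begin{equation}\label{eq:bias}
\|\Delta_j\|_2\le15\Lambda2^{-j}\omega,\qquad
\Bigl\|M_s-\sum_{j=1}^{k-1}N^j_s\Bigr\|_2\le10\Lambda2^{-k}\omega.
\end{equation}
Fix $j$ and $r=\lfloor s\rfloor_{k-j}$. Given $\cF_r$, the brackets in \eqref{eq:Mhat} are independent with mean $N^j_r$, and each has the same unconditional law as $\Delta_j$. Their average therefore has $\|\cdot\|_2$-distance at most $4^{j-k}\|\Delta_j\|_2$ from $N^j_r$. For $s=0$, this and \eqref{eq:bias} prove (ii).

Next we bound the error caused by the coarse grids. Let $h=\tau16^{j-k}$. Martingale increments are orthogonal, so
\[
\frac1\tau\int_0^\tau\bigl\|N^j_s-N^j_{\lfloor s\rfloor_{k-j}}\bigr\|_2^2\,ds
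\le\frac h\tau\sum_{r\in\grid_{k-j}\setminus\{\tau\}}\|N^j_{r+h}-N^j_r\|_2^2
\le16^{j-k}\|\Delta_j\|_2^2.
\]
Combining the three error terms, we obtain
\begin{equation}\label{eq:Merr}
\Bigl(\frac1\tau\int_0^\tau\|\widehat M^k_s-M_s\|_2^2\,ds\Bigr)^{1/2}
\le10\Lambda2^{-k}\omega+2\sum_{j=1}^{k-1}4^{j-k}\,15\Lambda2^{-j}\omega
\le40\Lambda2^{-k}\omega.
\end{equation}
Enlarge the filtration at time $0$ by all auxiliary randomness. Then $B$ remains a Brownian motion and $\widehat M^k$ is adapted. The number $D=\sup_s\|\widehat U^k_s-U_s\|_2$ is finite. The It\^o isometry, \eqref{eq:coef}, \eqref{eq:apriori} and \eqref{eq:Merr} give
\begin{equation}\label{eq:D}
D\le2\sqrt\tau\Lambda\bigl(D+4^{-k}\omega+40\Lambda2^{-k}\omega+6\Lambda16^{-k}\omega\bigr)
\le\tfrac1{50}D+\tfrac{47}{50}2^{-k}\omega.
\end{equation}
Hence $D\le2^{-k}\omega$ and $\|\widehat U^k_\tau\|_2\le3\omega$. Applying \eqref{eq:oracle} conditionally on $\widehat U^k_\tau$ yields
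\[
\|\Xi_k(B)-M_\tau\|_2\le\Lambda D+4\cdot2^{-k}\omega\le5\Lambda2^{-k}\omega.
\]
This closes the induction and proves (i) and (ii).

Let $\mathcal C_k$ be the number of steps for $\Xi_k$, with $\mathcal C_0=0$. There are $256^{k-j}$ triples $(j,r,i)$ for each $j$, and each spliced path is generated on $\grid_j$ only. So, for an absolute constant $c_0$,
\[
\mathcal C_k\le c_0256^k+\mathfrak A\,1024^k+\sum_{j=1}^{k-1}256^{k-j}(\mathcal C_j+\mathcal C_{j-1}).
\]
Since $2\sum_{i\ge1}4^{-i}=\frac23$, induction gives $\mathcal C_k\le3(c_0+1)\mathfrak A\,1024^k$. The computation of $\widehat M^k_0$ is part of that of $\Xi_k$. This proves (iii).
\end{proof}

\section{Complexity analysis for optimal transport maps}\label{sec:cost}

We first truncate the system of Lemma~\ref{lem:ito} so that it fits Setting~\ref{set:MLP}. The truncation does not change the exact solution. We then apply Proposition~\ref{prop:MLP} on successive intervals.

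\begin{theorem}[Cost of approximating the flow]\label{thm:flow}
Assume Setting~\ref{set:FB} and let $\Phi=(p,H,S)$. Then there exist $\tau\in(0,1)$ and $K\ge1$, depending only on $\alpha$ and $\beta$, such that for all $n,k\in\N_0$ there is a randomized procedure $\widehat\Phi_{n,k}$ which satisfies for all $x\in\R^d$ that
\[
\|\widehat\Phi_{n,k}(x)-\Phi(n\tau,x)\|_2\le2^{-k}w(x)
\]
and which takes at most $K^n1024^k$ steps. Each step uses at most one evaluation and at most $Cd^5$ operations.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
By Lemma~\ref{lem:ito} and Proposition~\ref{prop:third} there is $\varrho\ge1$, depending only on $\alpha$ and $\beta$, such that every solution of \eqref{eq:forward} satisfies for $s\le\min\{1,t\}$ that
\begin{equation}\label{eq:range}
|J|\le\varrho,\qquad|J^{-1}|\le\varrho,\qquad|S[J,J,J]|\le\varrho.
\end{equation}
Let $\psi_1(r)=\max\{-\varrho,\min\{r,\varrho\}\}$ and $\psi_2(r)=r/\max\{r^2,\varrho^{-2}\}$. For a matrix $J$ put $\bar J=\psi_1^\circ(J)$ and $J^\dagger=\psi_2^\circ(J)^\top$. Both have operator norm at most $\varrho$. Under \eqref{eq:range} they equal $J$ and $J^{-1}$.

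Let $\Pi$ be the map which applies $\psi_1^\circ$ to the three flattenings of a tensor, one after the other. Each application multiplies one index by a matrix of operator norm at most one, so it does not increase the norm of any flattening. Hence $\Pi$ takes values in $\{|\cdot|\le\varrho\}$, and it is the identity on this set. For a matrix $H$ let $\bar H$ be obtained by projecting the eigenvalues of $(H+H^\top)/2$ onto $[\kappa^{-1/2},\kappa^{1/2}]$. All these maps are $C$-Lipschitz for $\|\cdot\|$ by Lemma~\ref{lem:tensor}(ii).

Let $\cM=\R^d\times\R^{d\times d}\times\R^{d\times d\times d}$ and $\cU=\R^d\times\R^{d\times d}\times\cM$. For $y=(x,J,\iota)\in\cU$ and $m\in\cM$ write $m-\iota=(m_1,m_2,m_3)$ and define
\[
\Theta(y,m)=\bigl(x,\ \bar J,\ m_1,\ \bar m_2,\ \Pi(m_3)[J^\dagger,J^\dagger,J^\dagger]\bigr)\in\cK_{\varrho^4},
\]
where $\bar m_2$ is formed like $\bar H$. The map $\Theta$ is $C$-Lipschitz by Lemma~\ref{lem:tensor}.

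Fix $t>0$, $x\in\R^d$ and $0<\tau\le\min\{1,t\}$. For $s\le\tau$ put
\[
U_s=\Bigl(X_s,\ J_s,\ \int_0^sf\,dr\Bigr),\qquad M_s=Y_s+\int_0^sf\,dr.
\]
By \eqref{eq:range}, $\Theta(U_s,M_s)=(X_s,J_s,p_s,H_s,S_s)$. Let $b$ and $\varsigma$ be the drift and diffusion coefficients of $U$ given by \eqref{eq:forward} and \eqref{eq:f}, composed with $\Theta$. Let
\begin{equation}\label{eq:G}
G(x',J,\iota)=\iota+\bigl(p(t-\tau,x'),\ H(t-\tau,x'),\ S(t-\tau,x')[\bar J,\bar J,\bar J]\bigr).
\end{equation}
The local martingale $M$ has a square integrable supremum, so $(U,M)$ solves \eqref{eq:FBSDE}. Moreover, $M_0=\Phi(t,x)$ and $\|U_0\|\le w(x)$.

We check the remaining assumptions of Setting~\ref{set:MLP} with $\omega=w(x)$. The coefficients depend on $s$ only through $\chi(t-s)$, and they are affine in it. So Corollary~\ref{cor:lip} gives \eqref{eq:coef}. Propositions~\ref{prop:third} and~\ref{prop:fourth} and Lemma~\ref{lem:tensor} show that $G$ is Lipschitz. Propositions~\ref{prop:third} and~\ref{prop:conv} give $\|G(0)\|\le C\sqrt d$. Thus the assumptions hold with a constant $\Lambda\ge1$ which depends only on $\alpha$ and $\beta$, and in particular not on $t$, $\tau$, $x$ or $d$. We now fix $\tau=10^{-4}\Lambda^{-4}$.

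Computing $(b,\varsigma)$ or $\bar J$ requires at most one evaluation, a bounded number of spectral decompositions of $d\times d$ matrices, and tensor contractions. The most expensive contraction is $Q_3$, which takes $O(d^5)$ operations. This proves the claim on the cost of a step.

Finally we argue by induction on $n$. For $n=0$ we have $\Phi(0,x)=(x,I,0)$. Suppose that the procedures $\widehat\Phi_{n,k}$ have been constructed, and take $t=(n+1)\tau$. Choose $k_1,k_2\in\N$ with $2^{k_1}\ge\varrho^3$ and $2^{k_2}\ge40\Lambda$. Define $\widehat G_k$ by \eqref{eq:G} with $\widehat\Phi_{n,k+k_1}(x')$ in place of $\Phi(n\tau,x')$, and count the formation of \eqref{eq:G} as one more step. Since $|\bar J|\le\varrho$, the error at $y=(x',J,\iota)$ is at most
\[
\varrho^32^{-k-k_1}w(x')\le2^{-k}(\omega+\|y\|).
\]
So \eqref{eq:oracle} holds with $\mathfrak A=2K^n1024^{k_1}$. Put $\widehat\Phi_{n+1,k}(x)=\widehat M_0^{k+k_2}$. By Proposition~\ref{prop:MLP} its error is at most $2^{-k}w(x)$, and it takes at most $2c_11024^{k_1+k_2}K^n1024^k$ steps. The choice $K=\max\{1,2c_11024^{k_1+k_2}\}$ closes the induction.
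\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $V(0)=W(0)=0$. Let $C$ be the constant of Proposition~\ref{prop:conv}. Choose the smallest $n,k\in\N$ with $Ce^{-\alpha n\tau/2}\le\eps/2$ and $2^{-k}\le\eps/2$. Let $\widehat T_\eps(x)$ be the first component of $\widehat\Phi_{n,k}(x)$. By Theorem~\ref{thm:flow} and Proposition~\ref{prop:conv} its error is at most $\eps w(x)$. Both $n$ and $k$ are at most $C\log(2/\eps)$, so $K^n1024^k\le\gamma\eps^{-\gamma}$ for some $\gamma$ depending only on $\alpha$ and $\beta$. This proves (i).

For (ii), let $Z$ be centered Gaussian with covariance $\alpha^{-1}I$. Its potential belongs to $\cV_d$. Let $T^0$ be the optimal map from its law to $\mu$, and let $\widehat T^0_\eps$ be the approximation from (i). Put $X=T^0(Z)$, $\widehat X=\widehat T^0_\eps(Z)$ and $\widehat Y=\widehat T_\eps(\widehat X)$. Integration by parts gives $\|X\|_2\le\sqrt{d/\alpha}$. Hence (i) and the Lipschitz continuity of $T$ imply
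\begin{equation}\label{eq:plan}
\|\widehat X-X\|_2\le C\eps\sqrt d,\qquad
\|\widehat Y-T(X)\|_2\le\eps\bigl(\sqrt d+\|\widehat X\|_2\bigr)+\sqrt\kappa\,\|\widehat X-X\|_2\le C\eps\sqrt d.
\end{equation}
Replacing $\eps$ by $\eps/C$ proves (ii).

For (iii), take $N=\lceil\eps^{-2}\rceil$ independent copies of this construction and put
\[
\widehat{\mathsf W}=\Bigl(\frac1N\sum_{i=1}^N\|\widehat X_i-\widehat Y_i\|^2\Bigr)^{1/2},\qquad
D=\Bigl(\frac1N\sum_{i=1}^N\|X_i-T(X_i)\|^2\Bigr)^{1/2}.
\]
By \eqref{eq:plan}, $\|\widehat{\mathsf W}-D\|_2\le C\eps\sqrt d$. The variable $D$ is a $CN^{-1/2}$-Lipschitz function of $(Z_1,\dots,Z_N)$, so the Gaussian Poincar\'e inequality gives $\operatorname{Var}(D)\le C/N$. Since $\E D^2=\mathsf W_2(\mu,\nu)^2$, we have $(\mathsf W_2(\mu,\nu)-\E D)^2\le\operatorname{Var}(D)$. Hence $\|D-\mathsf W_2(\mu,\nu)\|_2\le C\eps$. Replacing $\eps$ by $\eps/C$ and enlarging $\gamma$ proves (iii) and completes the proof of Theorem~\ref{thm:main}.
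\end{proof}

\begin{remark}\label{rem:grad}
Proposition~\ref{prop:MLP} remains true if each computation of $b$ or $\varsigma$ in the Euler scheme of level $k$ has an additional error of at most $2^{-k}\omega$. This only changes $47$ to $48$ in \eqref{eq:D}. By \eqref{eq:class}, difference quotients of $\nabla V$ and $\nabla W$ with a mesh polynomial in $2^{-k}/d$ approximate the second and third derivatives to this accuracy, uniformly in space. Hence every evaluation can be replaced by $O(d^2)$ computations of $\nabla V$ and $\nabla W$.
\end{remark}

\end{document}
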